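\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\cx}{C}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ulp}{\underline{p}}
\newcommand{\ulx}{\underline{x}}
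\newcommand{\ulz}{\underline{z}}
\newcommand{\ags}{\cA\langle\!\langle \ulx \rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Lower bounds for noncommutative circuits with division]{Quadratic realizations and exponential lower bounds for noncommutative circuits with division}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A noncommutative circuit with division computes an element of the free skew field by additions, multiplications and inversions, and may reuse its intermediate results. We prove exponential lower bounds in this model over every field. The Cayley determinant and the permanent of an $n\times n$ matrix require $2^{\Omega(n)}$ multiplications and inversions, and an explicit polynomial of degree $4k$ in $g$ variables requires $g^{\Omega(k)}$. These bounds are optimal up to the constants in the exponents.

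The obstacle is that a circuit of size $s$ is only known to be defined on matrices of size exponential in $s$, so lower bounds for division-free circuits do not carry over. We expand the circuit about such a matrix point and obtain a quadratic realization with $m\times m$ matrix coefficients. A regrouping identity for products of many copies of this realization then makes it possible to apply the recently discovered Euclidean prices of tensors with a loss that is polynomial in $\log m$.
\end{abstract}

\maketitle

\section{Introduction}

Noncommutative rational functions form the free skew field \cite{Ami,Co,KVV}, which is the universal setting for computations with matrices of unspecified size. Block Gaussian elimination, Schur complements and quasideterminants \cite{GGRW} are examples of such computations. Their complexity theory was initiated by Hrube\v{s} and Wigderson \cite{HW}. There are two models: \emph{formulas}, that is, rational expressions, and \emph{circuits}, in which an intermediate result can be used repeatedly. Circuits are exponentially stronger, since an entry of the inverse of a generic $n\times n$ matrix has circuits of polynomial size but only formulas of size $2^{\Omega(n)}$ \cite{HW}.

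Formulas are governed by realization theory. A rational expression can be written in terms of the inverse of a linear pencil whose size is linear in the length of the expression \cite{CR,HW}. Vol\v{c}i\v{c} \cite{Vol} developed realizations about an arbitrary matrix point by means of generalized power series, and showed that their minimal dimension, the Sylvester degree, does not depend on the point. Hrube\v{s} and Wigderson asked for an explicit polynomial without small formulas with division, and Derksen and Makam \cite{DM} deduced from their size bound for linear pencils that the determinant is such a polynomial. Linear realizations say little about circuits, because a circuit can double the Sylvester degree at every step.

For circuits \emph{without} division, the lower bound problem posed by Nisan \cite{Nis} was solved very recently. Raz \cite{Raz}, and independently Liu \cite{Liu} and Sra (see \cite[Section 1.1]{Raz}), obtained exponential bounds from the Euclidean prices of tensors introduced by OpenAI \cite{OAI}. In the commutative setting this would settle the case with division as well, by Strassen's method of expanding a circuit about a point of its domain \cite{Str1}. However, a circuit that inverts $z_1z_2-z_2z_1$ has no scalar point in its domain. One has to expand about a tuple of $m\times m$ matrices, and the cost of eliminating divisions is then polynomial in $m$ \cite{HW}. For a circuit of size $s$ the available bound is $m=2^{O(s)}$; a polynomial bound would solve the open problem of rational identity testing for circuits, cf.\ \cite{ACDM}. Along this route an exponential lower bound shrinks to a linear one. To our knowledge, no superpolynomial lower bound for an explicit function was known for circuits with division.

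This paper establishes exponential ones. Let $\cx(f)$ be the least number of multiplications and inversions needed to compute $f$ in the free skew field, with linear combinations free of charge, and let
\begin{equation}\label{e:fk}
f_k=\sum_{|w|=2k}ww,
\end{equation}
where $w$ runs over the words of length $2k$ in $z_1,\dots,z_g$. We prove that over every field
\begin{equation}\label{e:main}
\cx(f_k)\ge \frac{g^{k/36}}{4k},\qquad
\cx(\Det_n)\ge\frac{2^{n/144}}{2n},\qquad
\cx(\Per_n)\ge\frac{2^{n/144}}{2n}
\end{equation}
for all $g\ge2$, $k\ge1$ and $n\ge4$. Here $\Det_n$ and $\Per_n$ are the Cayley determinant and permanent. Thus Gaussian elimination, which yields all quasideterminants in polynomially many steps, has no counterpart for the Cayley determinant, however deeply inversions are nested. We have not tried to optimize the constants.

\subsection{Main results and outline}

Section \ref{sec2} fixes the terminology for circuits and generalized series, and states the two theorems that we use without proof: the size bound of Derksen and Makam, and the existence of Euclidean prices.

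In Section \ref{sec3} we define quadratic realizations, which play the same role for circuits as linear realizations do for formulas. By Lemma \ref{l:point} and Proposition \ref{p:real}, a circuit of length $s$ gives a quadratic realization of dimension $s$ with $m\times m$ coefficients, where $m=8^s$.

Section \ref{sec4} contains two algebraic identities. Proposition \ref{p:split} splits the coefficient tensor of a quadratic realization into two parts and records how each of them acts on the matrix coefficients. Proposition \ref{p:regroup}, the main new ingredient, regroups a product of many copies of this splitting.

Our central result is Theorem \ref{t:real} in Section \ref{sec5}. It says that a quadratic realization of $f_k$ has either exponential dimension or coefficients of doubly exponential size.

The bounds \eqref{e:main} are derived in Section \ref{sec6}, see Theorems \ref{t:fk} and \ref{t:det}. There we also treat computations that may solve nonsingular systems of equations.

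\subsection{Differences with the division-free theory}

The polynomial \eqref{e:fk} and its embedding into the permanent come from the work of Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY}. They also showed that the coefficient tensor of a small division-free circuit is a short sum of products $PQ$, where $Q$ depends on the letters in an interval of positions and $P$ on the remaining ones. Raz \cite{Raz} places the positions in the plane and observes that each such product has a smaller price than the tensor of $f_k$. Our price estimate (Lemma \ref{l:network}) follows his.

After expansion about a matrix point, $P$ and $Q$ are matrices. Passing to their entries multiplies the number of products by a power of $m$, which is far too much. This is not a mere defect of bookkeeping, as matrix coefficients can destroy rank. If $\gamma_l$ and $\gamma_l'$ are the exterior multiplications and contractions on $\bigwedge\F^N$, then the Clifford relations give
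$$\Big(\sum_{l=1}^N u_lv_l\Big)I=PQ+QP,\qquad P=\sum_l u_l\gamma_l,\quad Q=\sum_l v_l\gamma_l'$$
for commuting variables $u_l,v_l$. A proof must therefore keep track of where and in which order the coefficients act.

We distribute the coefficients over four tensor factors, called registers. In every product $PQ$, three registers turn out to cost nothing. The fourth one is used by $Q$ alone and adds about $\log m$ to the price. This cost could be shared by $t$ copies of the product that use the same register. The difficulty is that there are two kinds of products, and a register that should be shared for one kind must not be shared for the other. Proposition \ref{p:regroup} resolves the conflict by assigning registers to copies adaptively. It spends exponentially many copies to obtain $t$ useful ones, but these can be described by $O(t\log t)$ bits, and the other copies do not affect the estimate. Taking $t$ of order $\log m$ gives the theorem.

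\section{Preliminaries}\label{sec2}

Here we introduce the model of computation and the tools used later. Throughout, $\F$ is a field of arbitrary characteristic, $[n]=\{1,\dots,n\}$, and logarithms are to base $2$.

\subsection{Rational circuits}

Let $\ulz=(z_1,\dots,z_g)$ be noncommuting variables.

\begin{defn}
A \emph{rational circuit of length $s$} is a list of instructions
$$r_l:=a_lb_l\qquad\text{or}\qquad r_l:=a_l^{-1}\qquad (l=1,\dots,s),$$
where $a_l$ and $b_l$ are $\F$-linear combinations of $1,\ulz,r_1,\dots,r_{l-1}$, together with an \emph{output}, which is an $\F$-linear combination of $1,\ulz,r_1,\dots,r_s$. Its \emph{domain} consists of the tuples in $\bigcup_m M_m(\overline{\F})^g$ at which all the inversions can be performed. The circuit \emph{computes} $f\in\F\langle\ulz\rangle$ if its domain is nonempty and its output agrees with $f$ on the domain. The least length of a circuit computing $f$ is denoted $\cx(f)$.
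\end{defn}

By the construction of the free skew field through matrix evaluations \cite{KVV,HW}, this is the same as executing the instructions in the free skew field. In particular, $\cx(f)$ is at most the number of gates in any circuit with division for $f$ in the sense of \cite{HW}. A circuit over $\F$ is also a circuit over $\overline{\F}$, so in the proofs of lower bounds \emph{we assume that $\F$ is algebraically closed}.

A \emph{pencil} of size $D$ is a matrix $L=A_0+\sum_jA_jz_j$ with $A_j\in M_D(\F)$. It is evaluated at matrices by means of the Kronecker product. The next statement is \cite[Theorem 1.8]{DM}, applied to the homogenization of $L$.

\begin{thm}[Derksen--Makam]\label{t:DM}
If a pencil of size $D$ is invertible at some tuple of matrices, then for every $m\ge D$ it is invertible at some tuple in $M_m(\F)^g$.
\end{thm}

\subsection{Generalized series}\label{subs:series}

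Let $\cA=M_m(\F)$ and $\ulx=(x_1,\dots,x_g)$. As in \cite[Section 3]{Vol}, the algebra of \emph{generalized series} $\ags$ is the $(\ulx)$-adic completion of the free product $\cA *_\F\F\langle\ulx\rangle$. For a word $w=x_{j_1}\cdots x_{j_d}$, the $w$-component of a series $S$ is
$$[S,w]\in \cA x_{j_1}\cA\cdots\cA x_{j_d}\cA\cong\cA^{\otimes(d+1)}.$$
We write $S_{(d)}=\sum_{|w|=d}[S,w]$. A series is invertible precisely when its constant term $[S,1]$ is.

We access these components through triangular matrices. Let $\cB$ be a unital $\F$-algebra, let $\iota_0,\dots,\iota_d\colon\cA\to\cB$ be unital homomorphisms, and let $\xi_{ij}$ for $i\in[d]$, $j\in[g]$ be central elements of $\cB$. Index the matrix units $E_{ii'}$ of $M_{d+1}(\cB)$ by $0,\dots,d$. The assignments
\begin{equation}\label{e:theta}
\theta(\alpha)=\diag\big(\iota_0(\alpha),\dots,\iota_d(\alpha)\big),\qquad
\theta(x_j)=\sum_{i=1}^d\xi_{ij}E_{i-1,i}
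\end{equation}
define a homomorphism on the free product which vanishes in degrees above $d$, and hence a homomorphism $\theta\colon\ags\to M_{d+1}(\cB)$. The image of a monomial $\alpha_0x_{j_1}\alpha_1\cdots x_{j_e}\alpha_e$ is supported on the $e$-th superdiagonal, and its $(i,i+e)$-entry is
\begin{equation}\label{e:entry}
\iota_i(\alpha_0)\iota_{i+1}(\alpha_1)\cdots\iota_{i+e}(\alpha_e)\,\xi_{i+1,j_1}\cdots\xi_{i+e,j_e}.
\end{equation}

\subsection{Euclidean prices}

A \emph{placed tensor} is a finite array over $\F$ in which every index is assigned a point of the Euclidean plane, called its \emph{site}. Indices with a common site are read as a single index. A placed tensor with set of sites $Y$ is thus an element of a space $\bigotimes_{y\in Y}\F^{n_y}$. A \emph{wire of dimension $n$} between $u,v\in\R^2$ is the $n\times n$ identity matrix with one index at $u$ and the other at $v$; we allow $u=v$.

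The following theorem is due to OpenAI \cite{OAI}. We quote it from \cite[Section 4.3, Theorem 2]{Raz}, specialized to the plane, where the normalized mean width used there equals half the perimeter of the convex hull. The function $\pi$ is obtained from points of Strassen's asymptotic spectrum \cite{Str2}, but only the listed properties are needed.

\begin{thm}[Euclidean pricing]\label{t:price}
Over every field there is a function $\pi$ on placed tensors, with $\pi(0)=-\infty$ and $0\le\pi(T)<\infty$ for $T\neq0$, such that:
\begin{enumerate}[\rm(1)]
\item $\pi(T\otimes T')=\pi(T)+\pi(T')$, where all indices keep their sites;
\item applying a linear map to the whole factor at each site does not increase $\pi$;
\item a wire of dimension $n$ between $u$ and $v$ has price $\|u-v\|\log n$;
\item if $T_1,\dots,T_N$ have the same indices, placed in the same way on a set $Y$, then
$$\pi(T_1+\cdots+T_N)\le\max_i\pi(T_i)+\delta(Y)\log N,$$
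where $\delta(Y)$ is half the perimeter of the convex hull of $Y$.
\end{enumerate}
\end{thm}

\section{Quadratic realizations}\label{sec3}

In this section we pass from circuits to generalized series. We first find an expansion point of controlled size, and then describe the expansion by a system of quadratic equations.

\subsection{A point in the domain}

The next lemma combines Theorem \ref{t:DM} with the usual linearization of rational operations, cf.\ \cite{CR,HW,Vol}.

\begin{lem}\label{l:point}
If a rational circuit of length $s\ge1$ has nonempty domain, then its domain meets $M_m(\F)^g$ for $m=8^s$.
\end{lem}

\begin{proof}
Let $\ell$ be a column of $2s$ linear forms in $\ulz$ that contains the $\ulz$-parts of all $a_l$ and $b_l$. For $0\le l\le s$ we construct a pencil $L_l$ of size $D_l$ and a constant column $\bb_l$ with the following property. The pencil $L_l$ is invertible exactly at the tuples where the first $l$ instructions can be executed, and at these tuples $1,r_1,\dots,r_l$ and the entries of $\ell$ are fixed $\F$-linear combinations of the entries of $L_l^{-1}\bb_l$. Start with
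$$L_0=\begin{pmatrix}1&0\\-\ell&I_{2s}\end{pmatrix},\qquad \bb_0=\begin{pmatrix}1\\0\end{pmatrix}.$$
Given $L=L_{l-1}$ and $\bb=\bb_{l-1}$, put $\vv=L^{-1}\bb$ and choose a constant row $\cc$ with $a_l=\cc\vv$. If $r_l=a_lb_l$, write also $b_l=\cc'\vv$ and set
$$L_l=\begin{pmatrix}L&0\\-\bb\cc'&L\end{pmatrix},\quad
\bb_l=\begin{pmatrix}\bb\\0\end{pmatrix},\qquad\text{so that}\quad
L_l^{-1}\bb_l=\begin{pmatrix}\vv\\ \vv b_l\end{pmatrix}.$$
If $r_l=a_l^{-1}$, set
$$L_l=\begin{pmatrix}L&0&0\\0&L&-\bb\\0&\cc&0\end{pmatrix},\quad
\bb_l=\begin{pmatrix}\bb\\0\\1\end{pmatrix},\qquad\text{so that}\quad
L_l^{-1}\bb_l=\begin{pmatrix}\vv\\ \vv a_l^{-1}\\ a_l^{-1}\end{pmatrix}.$$
In the second case $L_l$ is invertible if and only if $L$ and the Schur complement $\cc L^{-1}\bb=a_l$ are. So the required property persists in both cases.

Since $D_l+1\le2(D_{l-1}+1)$, we have $D_s<2^s(2s+2)\le8^s$. Now apply Theorem \ref{t:DM} to $L_s$.
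\end{proof}

\subsection{Expansion of a circuit}

Let $\cL\subset\ags$ be the $\cA$-bimodule generated by $x_1,\dots,x_g$. For a bimodule $\cM\subseteq\ags$ let $\cM^2$ be the linear span of the products of two of its elements.

\begin{defn}\label{d:real}
Let $S_1,\dots,S_s\in\ags$ have zero constant terms, and let $\cM$ be the $\cA$-bimodule generated by $\ulx$ and $S_1,\dots,S_s$. We say that $(S_1,\dots,S_s)$ is a \emph{quadratic realization of dimension $s$} of a series $S$ if
$$\cM\subseteq\cL+\cM^2\qquad\text{and}\qquad S\in\cA+\cM.$$
\end{defn}

For $\cA=\F$ this is a proper algebraic system of degree two in $s$ unknowns \cite{SS}. It can also be seen as the quadratic analog of the stable modules in \cite[Section 3]{Vol}. Note that only the unknowns are counted; the number of terms in their equations is unrestricted.

\begin{prop}\label{p:real}
Suppose a rational circuit of length $s$ computes the polynomial $f$ and is defined at $\ulp\in\cA^g$. Then $f(\ulp+\ulx)\in\ags$ has a quadratic realization of dimension $s$.
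\end{prop}

\begin{proof}
Execute the instructions in $\ags$ with $\ulz=\ulp+\ulx$. This is possible because the constant terms of the resulting series are the values at $\ulp$. Write $T=T^0+\widetilde T$ with $T^0=[T,1]$, and set $S_l=\widetilde r_l$. Depending on the instruction, we have
$$\widetilde r_l=a_l^0\,\widetilde b_l+\widetilde a_l\,b_l^0+\widetilde a_l\,\widetilde b_l
\qquad\text{or}\qquad
\widetilde r_l=-(a_l^0)^{-1}\big(\widetilde a_l\,r_l^0+\widetilde a_l\,\widetilde r_l\big).$$
By induction on $l$, all $S_l$ lie in the bimodule $\cL+\cM^2$. Hence they form a quadratic realization of the output $S$.

It remains to check that $S=f(\ulp+\ulx)$. Given $w=x_{j_1}\cdots x_{j_d}$, consider \eqref{e:theta} for $\cB=\cA^{\otimes(d+1)}$, the inclusions $\iota_i$ of the tensor factors, and $\xi_{ij}=\delta_{j,j_i}$. By \eqref{e:entry} we have $\theta(T)_{0d}=[T,w]$ for every series $T$. Applying $\theta$ to the above computation shows that the matrix tuple $\theta(\ulp+\ulx)$ belongs to the domain of the circuit, with output $\theta(S)$. Therefore $\theta(S)=\theta(f(\ulp+\ulx))$, and so the $w$-components of the two series agree.
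\end{proof}

\section{Splitting and regrouping}\label{sec4}

This section is purely algebraic. In Subsection \ref{subs:split} we turn a quadratic realization of $f_k$ into an identity $F\cdot1=U+V$ with matrix coefficients. In Subsection \ref{subs:regroup} we multiply many such identities and bring the product to a form suitable for estimates.

\subsection{Four registers}\label{subs:split}

Let $\xi_{ij}$ be commuting variables, where $j\in[g]$ and $i$ ranges over a finite set of \emph{positions}. For a set of positions $I$ let $\cX_I$ be the span of the monomials $\prod_{i\in I}\xi_{i,j_i}$. For now the set of positions is $[4k]$, divided into the blocks
$$B_b=\{(b-1)k+1,\dots,bk\}\qquad(b=1,2,3,4).$$
The coefficient tensor of $f_k$ is the multilinear form
\begin{equation}\label{e:F}
F=\prod_{i=1}^{2k}\Big(\sum_{j=1}^g\xi_{ij}\,\xi_{i+2k,j}\Big)\in\cX_{[4k]}.
\end{equation}

The factors of a tensor power of $\cA$ are called \emph{registers}. A polynomial in the $\xi_{ij}$ with coefficients in this tensor power \emph{avoids} a register if its coefficients lie in the subalgebra generated by the other registers; otherwise it \emph{uses} the register. Two polynomials commute if no register is used by both.

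\begin{prop}\label{p:split}
Suppose a series $S\in\ags$ with $S_{(4k)}=f_k(\ulx)$ has a quadratic realization of dimension $s$. Then $F\cdot 1=U+V$ in $\cA^{\otimes4}\otimes\cX_{[4k]}$, where
\begin{equation}\label{e:UV}
U=\sum_{I\in\cI}\sum_{l=1}^sP_{I,l}Q_{I,l},\qquad
V=\sum_{I\in\cI'}\sum_{l=1}^sP'_{I,l}Q'_{I,l}
\end{equation}
and the following hold:
\begin{enumerate}[\rm(1)]
\item $\cI$ and $\cI'$ have at most $2k^2$ members each, with
$$B_2\subseteq I\subseteq B_1\cup B_2\cup B_3\ \ (I\in\cI),\qquad
B_3\subseteq I\subseteq B_2\cup B_3\cup B_4\ \ (I\in\cI');$$
\item $Q_{I,l},Q'_{I,l}\in\cA^{\otimes4}\otimes\cX_I$ and $P_{I,l},P'_{I,l}\in\cA^{\otimes4}\otimes\cX_{[4k]\setminus I}$;
\item $P_{I,l}$ avoids register $2$ and $Q_{I,l}$ avoids register $4$;
\item $P'_{I,l}$ avoids register $3$ and $Q'_{I,l}$ avoids register $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\chi(0)=1$ and $\chi(i)=b$ for $i\in B_b$. Let $\theta$ be the homomorphism \eqref{e:theta} for $d=4k$ and $\cB=\cA^{\otimes4}\otimes\F[\xi]$, where $\iota_i$ is the inclusion of register $\chi(i)$. For $0\le i\le j\le4k$ let $\cE_{ij}$ consist of the elements of $\cA^{\otimes4}\otimes\cX_{\{i+1,\dots,j\}}$ that use only the registers $\chi(i),\dots,\chi(j)$. Then $\cE_{ih}\cE_{hj}\subseteq\cE_{ij}$, and \eqref{e:entry} shows that $\theta(T)_{ij}\in\cE_{ij}$ for every series $T$ and that
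$$\theta(S)_{0,4k}=F\cdot1.$$

Let $S_l$ and $\cM$ be as in Definition \ref{d:real}. Call a pair $(i,j)$ \emph{opposite} if $(\chi(i),\chi(j))$ equals $(1,3)$ or $(2,4)$. Such a pair has $j-i\ge2$, so the $(i,j)$-entry vanishes on $\theta(\cL)$. Consequently
\begin{equation}\label{e:opposite}
\theta(T)_{ij}\in\sum_{l=1}^s\cE_{ii}\,\theta(S_l)_{ij}\,\cE_{jj}
\qquad\text{for $T\in\cM$ and $(i,j)$ opposite.}
\end{equation}
If $\chi(i)=1$ and $\chi(j)=4$, let
$$\cN_{ij}=\sum_{(i',j')}\sum_{l=1}^s\cE_{ii'}\,\theta(S_l)_{i'j'}\,\cE_{j'j},$$
where the first sum runs over the opposite pairs with $i\le i'<j'\le j$.

We claim that $\theta(T)_{ij}\in\cN_{ij}$ for all $T\in\cM$, and argue by induction on $j-i$. Since $\cM\subseteq\cL+\cM^2$ and $j-i\ge2$, we may assume that $T=T'T''$ with $T',T''\in\cM$. These series have no constant terms, so
$$\theta(T)_{ij}=\sum_{i<h<j}\theta(T')_{ih}\,\theta(T'')_{hj}.$$
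If $\chi(h)=1$, the induction hypothesis applies to the second factor, and if $\chi(h)=4$, it applies to the first one. If $\chi(h)=2$, then $(h,j)$ is opposite, and if $\chi(h)=3$, then $(i,h)$ is opposite; in these cases we use \eqref{e:opposite}. Thus every summand lies in $\cN_{ij}$, which proves the claim. As $S\in\cA+\cM$, it follows that $F\cdot1\in\cN_{0,4k}$.

Finally we apply the linear map $\tau$ that transposes registers $3$ and $4$. It fixes $F\cdot1$. Consider a term $u\,a\,v$ of $\cN_{0,4k}$, where $(i,j)$ is opposite, $a=\theta(S_l)_{ij}$, $u\in\cE_{0i}$ and $v\in\cE_{j,4k}$. Then $u$ uses only registers $1,2$ and $v$ uses only registers $3,4$, whence
$$\tau(u\,a\,v)=\big(u\,\tau(v)\big)\,\tau(a).$$
For a pair of the kind $(1,3)$, the first factor avoids register $2$ and the second one avoids register $4$. For a pair of the kind $(2,4)$, they avoid registers $3$ and $1$, respectively. Collecting the terms with the same $(i,j,l)$ and putting $I=\{i+1,\dots,j\}$ gives \eqref{e:UV}. There are $k(k+1)$ pairs of the first kind and $k^2$ of the second, and their intervals satisfy (1).
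\end{proof}

\begin{rem}
The induction expresses a familiar planar case of Tucker's lemma: if the vertices of a polygon are divided into four arcs, then every triangulation has a diagonal joining two opposite arcs.
\end{rem}

\subsection{The regrouping identity}\label{subs:regroup}

Fix an integer $t\ge3$. A \emph{copy} is a sequence
$$e=(j_t,j_{t-1},\dots,j_i),\qquad i\in[t],\quad j_t,\dots,j_i\in\{0,\dots,t-1\},$$
and $i$ is its \emph{level}. Let $E$ be the set of all copies. A \emph{color} is an element of $[t^2]$.

Assume that for every copy $e$ and color $c$ we are given elements $F_e$, $U_{e,c}$, $V_{e,c}$ of some ring such that:
\begin{enumerate}[(a)]
\item $F_e$ is central and $F_e=U_{e,c}+V_{e,c}$;
\item if $e,e'$ have different levels and $c\neq c'$, then $U_{e,c}$ and $V_{e,c}$ commute with $U_{e',c'}$ and $V_{e',c'}$.
\end{enumerate}

\begin{defn}
Let $e_1,\dots,e_t$ be distinct copies. A \emph{$U$-run} is a product $U_{e_1,c}\cdots U_{e_t,c}$ with a single color and distinct levels. A \emph{$V$-run} is a product $V_{e_1,c_1}\cdots V_{e_t,c_t}$ with a single level and distinct colors.
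\end{defn}

\begin{prop}\label{p:regroup}
There is a set of at most $t^{3t}$ runs $W$ such that
\begin{equation}\label{e:regroup}
\prod_{e\in E}F_e=\sum_W J_W\,W.
\end{equation}
Here $J_W$ is a sum of products, each of which consists of exactly one factor of the form $F_e$, $U_{e,c}$ or $V_{e,c}$ for every copy $e$ that does not occur in $W$.
\end{prop}

\begin{proof}
We expand the left-hand side along a binary decision tree. To \emph{expand a copy $e$ in color $c$} means to move the central factor $F_e$ to the right end of the current product, replace it by $U_{e,c}+V_{e,c}$, and continue separately with the two resulting products.

Each branch of the tree maintains disjoint sets of colors $K_1,\dots,K_t$, which are initially empty and have fewer than $t$ elements until the branch stops. The branch proceeds in rounds. At the start of a round let $c$ be the least color outside $K_1\cup\dots\cup K_t$; it exists since $t(t-1)<t^2$. For $i=1,2,\dots$ in turn, expand the copy
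$$\big(|K_t|,|K_{t-1}|,\dots,|K_i|\big)$$
of level $i$ in color $c$, and act on the outcome as follows.
\begin{itemize}
\item If the new factor is a $U$ and $i<t$, go on to level $i+1$.
\item If the new factor is a $U$ and $i=t$, stop.
\item If the new factor is a $V$, add $c$ to $K_i$, empty the sets $K_1,\dots,K_{i-1}$, and end the round. If now $|K_i|=t$, stop.
\end{itemize}

The numbers $|K_t|,\dots,|K_1|$ behave like the digits of a counter. For a fixed $i$, the sequence $(|K_t|,\dots,|K_i|)$ is unchanged by a round that ends below level $i$, and increases lexicographically in a round that ends with a $V$ at level $i$ or higher. Hence no copy is expanded twice along a branch. In particular the procedure is well defined, the tree is finite, and $\prod_eF_e$ is the sum of the products at its leaves.

If a branch stops with a $U$, then the factors appended in its last round form a $U$-run at the right end of the product. This run is determined by its color and its copy of level $1$, so there are at most $t^{t+2}$ possibilities.

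Suppose a branch stops with $|K_i|=t$. Let $c_1,\dots,c_t$ be the final members of $K_i$ in the order of their insertion, and call the factors $V_{e_1,c_1},\dots,V_{e_t,c_t}$ responsible for these insertions \emph{selected}. The set $K_i$ is never emptied after the first selected factor. A subsequent $U$ at level $i$ would lead either to a stop with a $U$, or to a $V$ at a higher level, which would empty $K_i$. So every unselected factor to the right of $V_{e_\nu,c_\nu}$ has level less than $i$. It also belongs to a later round than $V_{e_\nu,c_\nu}$, and thus its color differs from $c_\nu\in K_i$. By (b), the selected factors can be moved to the right end of the product without changing their order, and there they form a $V$-run.

The sets $K_{i+1},\dots,K_t$ do not change during this period, so $e_\nu=(j_t,\dots,j_{i+1},\nu-1)$ with a common, possibly empty, prefix. The number of possible $V$-runs is therefore at most
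$$(1+t+\dots+t^{t-1})\,(t^2)^t\le2t^{3t-1}.$$
Since $t^{t+2}+2t^{3t-1}\le t^{3t}$, collecting the leaves with the same run gives \eqref{e:regroup}.
\end{proof}

\section{A lower bound for quadratic realizations}\label{sec5}

We now combine the identities of Section \ref{sec4} with Euclidean prices to prove the following result.

\begin{thm}\label{t:real}
Let $g\ge2$ and $k,s\ge1$, and let $\cA=M_m(\F)$ with $m\le8^s$. If a series $S\in\ags$ with $S_{(4k)}=f_k(\ulx)$ has a quadratic realization of dimension $s$, then
$$s\ge\frac{g^{k/36}}{4k}.$$
\end{thm}

A realization can be padded with zero series, so the theorem also applies to realizations of dimension less than $s$. For the rest of the section we assume its hypotheses, fix a splitting $F\cdot1=U+V$ as in Proposition \ref{p:split}, and set $t=3s$. Thus $t\ge3$ and $\log m\le t$.

\subsection{Registers and sites}

Let $E$ be the set of copies from Subsection \ref{subs:regroup}, and let $\cP=E\times[4k]$ be the new set of positions. The set of registers $\cR$ consists of
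\begin{itemize}
\item one register of type $1$ and one of type $4$ for every copy;
\item one register of type $2$ for every color;
\item one register of type $3$ for every level.
\end{itemize}
Put $\cC=\cA^{\otimes\cR}$. Define $F_e$, $U_{e,c}$ and $V_{e,c}$ by writing $F$, $U$ and $V$ in the positions $\{e\}\times[4k]$, and taking for the registers $1,2,3,4$ the type $1$ register of $e$, the register of $c$, the register of the level of $e$, and the type $4$ register of $e$. These elements of $\cC\otimes\F[\xi]$ satisfy (a) and (b).

An element of $\cC\otimes\cX_\cP$ is a tensor with one index in $[g]$ for every position, and a row index and a column index in $[m]$ for every register. To place them, let
$$y_1=(1,0),\quad y_2=(0,1),\quad y_3=-y_1,\quad y_4=-y_2,\qquad
q_U=\tfrac12y_2,\quad q_V=\tfrac12y_3.$$
The index of a position $p\in E\times B_b$ has the site $y(p)=y_b$. All row indices are placed at the origin. The column index of a register $\rho$ has the site $y(\rho)=q_U$ if $\rho$ is of type $1$ or $3$, and $y(\rho)=q_V$ if it is of type $2$ or $4$. The convex hull of the resulting set $Y$ of seven sites is a square with side $\sqrt2$, so $\delta(Y)=2\sqrt2$.

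Consider
$$\Phi=\Big(\prod_{e\in E}F_e\Big)\cdot1\in\cC\otimes\cX_\cP.$$
By \eqref{e:F} this is a tensor product of wires. There are $|\cP|/2$ wires of dimension $g$ and length $2$, and $|\cR|$ wires of dimension $m$ and length $\frac12$. Theorem \ref{t:price}(1,3) gives
\begin{equation}\label{e:Phi}
\pi(\Phi)=|\cP|\log g+\tfrac12|\cR|\log m.
\end{equation}

\subsection{The price of a product}

The next lemma is a version of the wire construction in \cite[Lemma 5.2]{Raz} for matrix coefficients.

\begin{lem}\label{l:network}
Let $I\subseteq\cP$, $\cR_0\subseteq\cR$ and $q\in\{q_U,q_V\}$. Suppose $T=\sum_{l=1}^NP_lQ_l$, where $P_l\in\cC\otimes\cX_{\cP\setminus I}$, and $Q_l\in\cC\otimes\cX_I$ uses only registers from $\cR_0$. Then
$$\pi(T)\le\pi(\Phi)-\sum_{p\in I}\big(1-\|y(p)-q\|\big)\log g
+\tfrac12\log N+\sum_{\rho\in\cR_0}\|y(\rho)-q\|\log m.$$
\end{lem}

\begin{proof}
Split the position indices as $(w,w')\in[g]^{I}\times[g]^{\cP\setminus I}$ and the column indices as $(\beta,\beta')\in[m]^{\cR_0}\times[m]^{\cR\setminus\cR_0}$, and let $\alpha\in[m]^\cR$ be the row indices. The entries of $T$ are
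\begin{equation}\label{e:entries}
\sum_{l=1}^N\ \sum_{\gamma\in[m]^{\cR_0}}P_l\big(w';\alpha,(\gamma,\beta')\big)\,Q_l(w;\gamma,\beta).
\end{equation}
Let $Z$ be the tensor product of the following wires:
\begin{itemize}
\item for every position $p$, a wire of dimension $g$ ending at $y(p)$, which starts at $q$ if $p\in I$ and at the origin otherwise;
\item for every register $\rho$, a wire of dimension $m$ ending at $y(\rho)$, which starts at $q$ if $\rho\in\cR_0$ and at the origin otherwise;
\item a wire of dimension $Nm^{|\cR_0|}$ between the origin and $q$, indexed by the pairs $(l,\gamma)$.
\end{itemize}
The indices of $Z$ at the origin are $(w',\beta',l,\gamma)$. We map the corresponding basis vector to the vector with coordinates $P_l(w';\alpha,(\gamma,\beta'))$, $\alpha\in[m]^\cR$. At $q$, the starting points of the wires and the last wire carry the indices $(w,\beta,l,\gamma)$. We map the corresponding basis vector to the scalar $Q_l(w;\gamma,\beta)$. The end points of the wires of the first two kinds, including those located at $q$, are left unchanged. By \eqref{e:entries}, these maps take $Z$ to $T$, and hence $\pi(T)\le\pi(Z)$.

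Since $\|q\|=\|y(\rho)\|=\frac12$ and $\|y(p)\|=1$, we have
\begin{align*}
\pi(Z)={}&\Big(|\cP\setminus I|+\sum_{p\in I}\|y(p)-q\|\Big)\log g+\tfrac12\log N\\
&+\Big(\tfrac12|\cR\setminus\cR_0|+\sum_{\rho\in\cR_0}\|y(\rho)-q\|+\tfrac12|\cR_0|\Big)\log m.
\end{align*}
Comparison with \eqref{e:Phi} finishes the proof.
\end{proof}

Observe that a register with $y(\rho)=q$ contributes nothing to this estimate, and that $P_l$ may use any number of registers.

\subsection{Proof of Theorem \ref{t:real}}

By Proposition \ref{p:regroup} we have $\Phi=\sum_WJ_WW$, where $J_W$ is multilinear in the positions of the copies not occurring in $W$. Substitute \eqref{e:UV} for each of the $t$ factors of $W$, and separate the terms according to the chosen intervals $I_1,\dots,I_t$. This writes $\Phi$ as a sum of at most $(2k^2t^3)^t$ elements of $\cC\otimes\cX_\cP$ of the form
\begin{equation}\label{e:term}
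T=J_W\sum_{l_1,\dots,l_t\in[s]}\big(P^{(1)}_{l_1}Q^{(1)}_{l_1}\big)\cdots\big(P^{(t)}_{l_t}Q^{(t)}_{l_t}\big).
\end{equation}
Here $P^{(\nu)}_l$ and $Q^{(\nu)}_l$ are the factors from \eqref{e:UV} for the interval $I_\nu$, written in the positions and registers of the $\nu$-th factor of $W$. We claim that
\begin{equation}\label{e:saving}
\pi(T)\le\pi(\Phi)-\frac{tk}{4}\log g+\frac t2\log s+\frac1{\sqrt2}\log m.
\end{equation}

Suppose first that $W=U_{e_1,c}\cdots U_{e_t,c}$ is a $U$-run. The only register common to two of its factors is the type $2$ register of $c$. By Proposition \ref{p:split}(3), all $P^{(\nu)}_l$ avoid it. Therefore $P^{(\nu)}_l$ commutes with $Q^{(\mu)}_{l'}$ for $\mu\ne\nu$, and
$$T=\sum_{l_1,\dots,l_t\in[s]}\big(J_WP^{(1)}_{l_1}\cdots P^{(t)}_{l_t}\big)\big(Q^{(1)}_{l_1}\cdots Q^{(t)}_{l_t}\big).$$
We apply Lemma \ref{l:network} with $q=q_U$, $N=s^t$ and $I=\bigcup_\nu\{e_\nu\}\times I_\nu$. Again by Proposition \ref{p:split}(3), we can take for $\cR_0$ the registers of types $1$ and $3$ together with the register of $c$. Only the last one has $y(\rho)\ne q$, and $\|q_V-q_U\|=1/\sqrt2$. Moreover, $\|y_2-q\|=\frac12$ and $\|y_1-q\|=\|y_3-q\|=\sqrt5/2$. Each $I_\nu$ consists of $B_2$ and at most $2k$ positions from $B_1\cup B_3$, so
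$$\sum_{p\in I}\big(1-\|y(p)-q\|\big)\ge t\Big(\frac k2-2k\Big(\frac{\sqrt5}{2}-1\Big)\Big)
=tk\Big(\frac52-\sqrt5\Big)>\frac{tk}4.$$
This proves \eqref{e:saving} for $U$-runs.

If $W$ is a $V$-run, then the only register common to two of its factors is the type $3$ register of their level. By Proposition \ref{p:split}(4), all $P^{(\nu)}_l$ avoid it, so \eqref{e:term} can be reordered in the same way. Now take $q=q_V$, and let $\cR_0$ consist of the registers of types $2$ and $4$ together with this one register of type $3$. Each $I_\nu$ consists of $B_3$ and at most $2k$ positions from $B_2\cup B_4$, so the same computation gives \eqref{e:saving}.

By Theorem \ref{t:price}(4) and \eqref{e:saving},
$$\pi(\Phi)\le\pi(\Phi)-\frac{tk}4\log g+\frac t2\log s+\frac1{\sqrt2}\log m+2\sqrt2\,t\log(2k^2t^3).$$
Cancel $\pi(\Phi)$, divide by $t$, and recall that $\log m\le t=3s$. We obtain
$$\frac k4\log g\le\Big(\frac12+6\sqrt2\Big)\log s+4\sqrt2\log k+\frac1{\sqrt2}+2\sqrt2\log54.$$
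The coefficients of $\log s$ and $\log k$ are less than $9$, and the constant term is less than $18$. Hence $\frac k4\log g\le9\log(4ks)$, which is the assertion. \qed

\section{Applications}\label{sec6}

In this last section we deduce the bounds \eqref{e:main}, and then extend the first of them to computations with implicit equations.

\subsection{An explicit hard polynomial}

\begin{thm}\label{t:fk}
For every field $\F$ and all $g\ge2$, $k\ge1$,
$$\frac{g^{k/36}}{4k}\le\cx(f_k)\le3g^{2k}.$$
\end{thm}

\begin{proof}
Let a circuit of length $s$ compute $f_k$. Then $s\ge1$, and by Lemma \ref{l:point} the circuit is defined at some $\ulp\in M_m(\F)^g$ with $m=8^s$. By Proposition \ref{p:real}, the series $f_k(\ulp+\ulx)$ has a quadratic realization of dimension $s$. Its component of degree $4k$ is $f_k(\ulx)$, so the lower bound follows from Theorem \ref{t:real}. For the upper bound, compute all words of length at most $2k$ and square those of length $2k$.
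\end{proof}

In particular, for every constant $a$ there is an explicit polynomial of bounded degree in $g$ variables that requires $\Omega(g^a)$ multiplications and inversions.

\subsection{Determinant and permanent}

For $n^2$ noncommuting variables $z_{ij}$ let
$$\Det_n=\sum_{\sigma\in S_n}\sign(\sigma)\,z_{1\sigma(1)}\cdots z_{n\sigma(n)},\qquad
\Per_n=\sum_{\sigma\in S_n}z_{1\sigma(1)}\cdots z_{n\sigma(n)}.$$
We use the projection onto $f_k$ from \cite{HWY,Raz}. It cannot be applied to a circuit with division, since it might send an inverted element to zero. We apply it to the expansion instead.

\begin{thm}\label{t:det}
For every field $\F$, all $n\ge4$ and $f\in\{\Det_n,\Per_n\}$,
$$\frac{2^{n/144}}{2n}\le\cx(f)\le n2^n.$$
\end{thm}

\begin{proof}
The upper bound is given by Laplace expansion along the last row, applied to all minors formed by initial sets of rows.

Write $n=4k+r$ with $0\le r\le3$, and let a circuit of length $s$ compute $f$. Let $f'$ be the determinant, respectively permanent, of the lower right $r\times r$ corner of $(z_{ij})$, with $f'=1$ if $r=0$. Put $m=8^s$. By Lemma \ref{l:point}, the domain of the circuit meets $M_m(\F)^{n^2}$ in a nonempty Zariski open set. The set where $f'$ is invertible is nonempty and open as well. Choose $\ulp$ in the intersection.

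By Proposition \ref{p:real}, the series $f(\ulp+\ulx)$ in the letters $x_{ij}$ has a quadratic realization $(S_1,\dots,S_s)$. Let $\varepsilon=-1$ for the determinant and $\varepsilon=1$ for the permanent. Let $\varphi$ be the continuous homomorphism to $\cA\langle\!\langle x_1,x_2\rangle\!\rangle$ that fixes $\cA$, satisfies
$$\varphi(x_{ii})=x_1\quad(i\le4k),\qquad
\varphi(x_{i,i+2k})=x_2,\quad\varphi(x_{i+2k,i})=\varepsilon x_2\quad(i\le2k),$$
and sends the remaining letters to $0$. It is immediate from Definition \ref{d:real} that $(\varphi(S_1),\dots,\varphi(S_s))$ is a quadratic realization of
$$S=\varphi\big(f(\ulp+\ulx)\big)\,f'(\ulp)^{-1}.$$

A permutation $\sigma$ contributes to $S_{(4k)}$ only if a letter survives in each of the first $4k$ rows. Then $\sigma$ preserves $[4k]$, and its restriction to $[4k]$ is a product of transpositions $(i\ \,i+2k)$, whose signs are compensated by $\varepsilon$. These restrictions produce every word $ww$ with $|w|=2k$ exactly once. The remaining rows contribute the right factor $f'(\ulp)$. Hence $S_{(4k)}=f_k(x_1,x_2)$, and Theorem \ref{t:real} gives
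\[
s\ge\frac{2^{k/36}}{4k}\ge\frac{2^{(n-3)/144}}{n}\ge\frac{2^{n/144}}{2n}.\qedhere
\]
\end{proof}

\begin{rem}
Let $D$ be a division ring of infinite dimension over its center $\F$, and assume that $\F$ is infinite. By Amitsur's theorem \cite{Ami}, $D$ satisfies only the rational identities of the free skew field. Therefore Theorems \ref{t:fk} and \ref{t:det} also hold for circuits over $\F$ that are defined at some tuple over $D$ and are only required to be correct on tuples over $D$.
\end{rem}

\subsection{Implicit equations}

Definition \ref{d:real} does not require the unknowns to be computed one after another. So Theorem \ref{t:real} also covers computations that extract square roots or solve Sylvester and Riccati equations, provided that they are nonsingular at a matrix point of at most exponential size.

\begin{cor}\label{c:implicit}
Let $\phi=(\phi_1,\dots,\phi_s)$ be noncommutative polynomials of degree at most $2$ in $\ulz$ and $s$ unknowns. Let $\cA=M_m(\F)$ with $m\le8^s$ and $\ulp\in\cA^g$. Suppose $T=(T_1,\dots,T_s)\in\ags^s$ satisfies $\phi(\ulp+\ulx,T)=0$, and the derivative of $\phi(\ulp,\cdot)\colon\cA^s\to\cA^s$ at the constant term of $T$ is invertible. If $T_1=f_k(\ulp+\ulx)$, then $s\ge g^{k/36}/(4k)$.
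\end{cor}

\begin{proof}
Put $S_l=T_l-[T_l,1]$ and define $\cM$ as in Definition \ref{d:real}. Expanding the equations about the constant terms shows that
$$\Lambda\cdot(S_1,\dots,S_s)^{\mathrm t}\in(\cL+\cM^2)^s$$
for a matrix $\Lambda\in M_s(\cA\otimes\cA^{\mathrm{op}})$ acting by two-sided multiplications. Under the isomorphism $M_s(\cA\otimes\cA^{\mathrm{op}})\cong\End_\F(\cA^s)$, this matrix corresponds to the given derivative, so it is invertible. Since $\cL+\cM^2$ is a bimodule, it contains every $S_l$. Thus $(S_1,\dots,S_s)$ is a quadratic realization of $T_1$, and Theorem \ref{t:real} applies.
\end{proof}

\begin{rem}
Our argument bypasses the elimination of divisions. It does not decide whether every polynomial of degree $d$ with a rational circuit of length $s$ has a division-free circuit of size polynomial in $s$, $d$ and $g$. We also do not know whether the restriction on $m$ in Theorem \ref{t:real} can be dropped.
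\end{rem}

\end{document}
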